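# Every graph can be augmented so that greedy routing takes $n^{o(1)}$ steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Kleinberg's small-world model, every vertex of a graph receives one random long-range link, and a message is always forwarded to the neighbor closest to its target. How fast can this routing be made in an arbitrary $n$-vertex graph? The best known upper bound was $\tilde O(n^{1/3})$ expected steps (Fraigniaud, Gavoille, Kosowski, Lebhar and Lotker, 2007), against a lower bound of $2^{\Omega(\sqrt{\log n})}$. Subpolynomial bounds were known only for modified routing rules. We prove that $2^{O((\log n)^{2/3})}$ steps suffice for unmodified greedy routing in every connected unweighted graph. The proof applies recursively the "jackpot" sampling that Lu and Tao used to sparsify proximity graphs.

## 1. Introduction

### 1.1 The problem

Let $G=(V,E)$ be a connected, undirected, unweighted graph with $n$ vertices and distance function $d$. An *augmentation scheme* gives each vertex $u$ a probability distribution on $V$. From it, $u$ independently draws one *link* $L(u)$. We read $L(u)=u$ as "no link".

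*Greedy routing* to a target $t$ moves from $u\ne t$ to a vertex that minimizes $d(\cdot,t)$ among $L(u)$ and the neighbors of $u$ in $G$. Ties may be broken by any rule that does not see the links of unvisited vertices.

Let $F(n)$ be the infimum of the numbers $F$ such that every $n$-vertex graph has a scheme under which greedy routing takes at most $F$ expected steps, for every source and target. The universal augmentation problem asks how $F(n)$ grows, and in particular whether it is polynomial in $n$.

### 1.2 Previous results

Polylogarithmic bounds are known for grids [11], graphs of bounded growth [5], bounded doubling dimension [13], bounded treewidth [6], and graphs excluding a fixed minor [1]. For general graphs, the following is known.

- Fraigniaud, Lebhar and Lotker [10] proved $F(n)\ge 2^{\Omega(\sqrt{\log n})}$.
- Uniformly random links give $F(n)=O(\sqrt n)$. Fraigniaud, Gavoille, Kosowski, Lebhar and Lotker [8] proved $F(n)=\tilde O(n^{1/3})$. To our knowledge this has remained the best upper bound.
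- Better bounds hold if the routing rule is changed. Fraigniaud and Gavoille [7] route according to a different metric. Fraigniaud and Giakkoupis [9] obtain $2^{(\log n)^{1/2+o(1)}}$ steps for a rule that refuses a long link unless it makes sufficient progress. Greedy routing cannot refuse a link, so these results do not bound $F(n)$.

Recent work on navigable graphs for point sets, such as [3, 4], concerns a different model, with no base graph.

### 1.3 New results

**Theorem 1.** *Every connected unweighted $n$-vertex graph has an augmentation scheme under which greedy routing takes*
$$2^{O((\log n)^{2/3})}$$
*expected steps, for every source, target and tie-breaking rule. For any fixed deterministic tie-breaking rule, a bound of the same form holds for all source–target pairs simultaneously with probability at least $1-1/n$.*

Thus $F(n)=n^{o(1)}$, which settles whether $F$ is polynomial. We do not determine the exact exponent of $\log n$ in $\log F(n)$; it now lies between $1/2$ and $2/3$. Section 5 shows that the theorem fails for graphs with arbitrary edge lengths, where $\Omega(n^{1/3})$ steps can be necessary.

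### 1.4 Method

Lu and Tao [12] combine a sparse graph on which greedy search is slow with a denser graph on which it is fast. They keep the out-edges of the fast graph only at a random sample of *jackpot* vertices, and each jackpot keeps all of them. The slow search soon meets a jackpot, and each jackpot makes progress that later steps cannot undo.

In our problem $G$ is the slow graph. There are two obstacles.

**Links can be harmful.** Without a bound on the doubling dimension, a link may carry the message a long way while bringing it only slightly closer to $t$. Greedy routing must follow it, possibly from one difficult region to another.

We therefore use $k$ levels of increasingly rare jackpots. The levels below $j$ together play the role of the slow graph for level $j$. A jackpot offers all the landmarks of its level in a ball of random radius. With constant probability, either it makes good progress, or it leaves the message at a point from which the lower levels accelerate. Because jackpots are rare, the lower levels have time to do so. Section 2 proves this for an abstract game.

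**A vertex has only one link.** A jackpot must offer many links together. Sections 3 and 4 simulate this with independent single links. We find small low-dimensional regions throughout the graph and spread each jackpot's links over concentric shells inside them.

We also use the landmark hierarchy of Thorup and Zwick [14], sampling from balls of many radii as in [8], and random radii as in low-diameter decompositions [2]. Lemma 4 is a discrete form of Riesz's rising sun argument.

**Notation.** $B(v,r)$ is the closed ball of radius $r$ around $v$. Assume $n\ge16$, and set
$$\ell=\lceil\log_2 n\rceil,\qquad k=\lceil \ell^{1/3}\rceil,\qquad K=\lceil 3\ell\, n^{1/k}\rceil .$$

## 2. The menu game

Let $(W,d)$ be a metric space with at most $n$ points, and let $\sigma_0\ge1$ be an integer. A *menu rule* assigns to each $z\in W$ a distribution $\pi_z$ on subsets of $W$, called *menus*. A menu may be empty. A menu $M$ is *attached* to a point $w$ if $\pi_w(M)>0$, or if $w\in M$ and $\pi_z(M)>0$ for some $z$.

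Given a 1-Lipschitz function $f:W\to[0,n]$, the game is played as follows. An adversary chooses a position $z_0$. At position $z_i$, a menu $M_i$ is drawn from $\pi_{z_i}$ with fresh randomness. The adversary sees the draw. It then either stops, or completes *round $i$* by choosing $z_{i+1}\in W$ with
$$f(z_{i+1})\le \min_{v\in M_i\cup\{z_i\}}f(v)-1,\qquad d\bigl(z_{i+1},\,M_i\cup\{z_i\}\bigr)\le\sigma_0. \tag{1}$$
The adversary may be adaptive and randomized.

The *drop* of a sequence of rounds is the decrease of $f$ over it. Every round has drop at least 1, so there are at most $n$ rounds.

Set $m=1000\ell$, $A=100m$ and $C=2\cdot10^5$. Define
$$\sigma_j=C^j\sigma_0,\qquad T_0=1,\qquad U_j=4\ell\sigma_jT_j,\qquad T_{j+1}=2mU_j,\qquad T=T_k .$$
These numbers depend only on $n$ and $\sigma_0$, and
$$T\le(8000\,\ell^2C^k\sigma_0)^k. \tag{2}$$

**Theorem 2.** *There is a menu rule, independent of $f$, such that:*

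*(a) every menu has at most $K$ points, and at most $K^3$ menus are attached to each point;*

*(b) for every $f$ and every adversary, the game has fewer than $T$ rounds with probability at least $3/4$.*

### 2.1 The rule

Fix sets $W=H_0\supseteq H_1\supseteq\dots\supseteq H_k=\emptyset$ such that, for all $z\in W$ and $j<k$, the set
$$N_j(z)=\{v\in H_j: d(z,v)<d(z,H_{j+1})\}$$
has at most $K$ points. Here $d(z,\emptyset)=\infty$.

Such sets exist by the argument of [14]. For $j<k-1$, put each point of $H_j$ into $H_{j+1}$ independently with probability $n^{-1/k}$. Then $\Pr[|N_j(z)|>K]\le(1-n^{-1/k})^K\le n^{-3}$. Also $\mathbb E|H_{k-1}|\le n^{1/k}$, so $\Pr[|H_{k-1}|>K]\le 1/3$. These failure probabilities sum to less than 1.

Define functions on $W$ by downward induction on $j$:
$$h_k\equiv(n+1)\sigma_k,\qquad R_j=h_{j+1}/A,\qquad h_j=\min\{d(\cdot,H_j),\,R_j\}.$$
Each $h_j$ is 1-Lipschitz, and each $R_j$ is $(1/A)$-Lipschitz. Also $0=h_0\le h_1\le\dots\le h_k$ and $h_j\le d(\cdot,H_j)$.

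A draw at $z$ is made as follows.

1. Choose a *level*. Level $j\in\{0,\dots,k-1\}$ has probability $1/(2U_j)$; these draws are the jackpots. With the remaining probability the level is $-1$ and the menu is empty.
2. For a level $j\ge0$, let $q=\lfloor R_j(z)\rfloor$. If $q=0$ or $d(z,H_j)>q$, the menu is empty.
3. Otherwise, let $c$ be a fixed point of $H_j$ nearest to $z$. Choose $r$ uniformly from $\{2q,\dots,6q-1\}$. The menu is $H_j\cap B(c,r)$.

The level of a round is the level of its draw. A menu from step 3 lies within distance $7q$ of $z$. Hence
$$d(z_i,z_{i+1})\le 7R_j(z_i)+\sigma_0\quad\text{if round $i$ has level }j\ge0. \tag{3}$$
A round of level $-1$ moves distance at most $\sigma_0$.

**Proof of Theorem 2(a).** Let $M$ be a nonempty level-$j$ menu drawn at $z$, and let $w\in M$. Then
$$d(w,H_{j+1})\ge h_{j+1}(w)\ge Aq-7q>12q,$$
while $M\subseteq B(w,12q)$. So $M\subseteq N_j(w)$, and $|M|\le K$.

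A level-$j$ menu is determined by its center $c\in M$ and its size. Thus at most $K^2$ level-$j$ menus contain $w$. The nonempty level-$j$ menus that can be drawn at $w$ are nested, so there are at most $K$ of them. In total, at most $kK^2+kK+1\le K^3$ menus are attached to $w$. ∎

### 2.2 The invariant

Fix $f$. Consider the following property of a play of the game.

> **$(Q_j)$** For all $a\le b$: if rounds $a,\dots,b-1$ all have level less than $j$, and their drop is less than $h_j(z_a)/\sigma_j$, then $b-a<T_j$ and $d(z_a,z_b)\le h_j(z_a)/2$.

Property $(Q_0)$ holds vacuously, since $h_0=0$. Property $(Q_k)$ implies that the game has fewer than $T$ rounds, because the total drop is at most $n<h_k/\sigma_k$.

**Lemma 3.** *Assume $(Q_j)$. If rounds $a,\dots,b-1$ have level less than $j$ and total drop $P$, then*
$$d(z_a,z_b)\le3\sigma_jP+h_j(z_a)/2 .$$

*Proof.* Cut the rounds greedily into nonempty pieces. A piece starting at position $y$ ends as soon as its drop is at least $h_j(y)/\sigma_j$. One incomplete piece may remain at the end.

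Consider a complete piece starting at $y$, and put $h=h_j(y)$. By $(Q_j)$, the position before its last round is within $h/2$ of $y$. By (3), the last round moves at most $7(3h/2)/A+\sigma_0\le h/2+\sigma_0$. So the piece moves at most $h+\sigma_0$. Its drop is at least $\max\{1,h/\sigma_j\}$, so it moves at most $2\sigma_j$ times its drop.

The complete pieces therefore end at a position $y'$ with $d(z_a,y')\le2\sigma_jP$. By $(Q_j)$, the incomplete piece moves at most $h_j(y')/2\le h_j(z_a)/2+\sigma_jP$. ∎

### 2.3 Good jackpots

Consider a draw of level $j\ge 0$ at $z$, and write $\sigma=\sigma_j$. If its menu is empty, call the draw *good*. Otherwise, with $q$ and $c$ as in the rule, define the nonincreasing function
$$g(r)=\min\{f(v): v\in (H_j\cap B(c,r))\cup\{z\}\}.$$
Call the draw *good* if its radius $r$ satisfies at least one of these conditions:

- **(G1)** $g(r)\le f(z)-q/(10\sigma)$.
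- **(G2)** $g(r+x)>g(r)-x/(10\sigma)$ for every integer $x$ with $1\le x\le q$.

**Lemma 4.** *Given the past and given that its level is $j$, a draw is good with probability at least $1/4$.*

*Proof.* We may assume that step 3 of the rule applies. We find $q$ good radii among the $4q$ possible ones.

If $g(5q)\le f(z)-q/(10\sigma)$, then the radii $5q,\dots,6q-1$ satisfy (G1). Otherwise $g(2q)-g(5q)<q/(10\sigma)$. Go through the integers in $[2q,4q)$ in increasing order. Whenever an uncovered $r$ violates (G2), with witness $x$, cover the interval $[r,r+x)$.

These intervals are disjoint and lie in $[2q,5q]$. For each of them, $g(r)-g(r+x)\ge x/(10\sigma)$. Their total length is therefore less than $q$. So more than $q$ integers in $[2q,4q)$ remain uncovered, and these satisfy (G2). ∎

The next lemma takes the place of the "log-drop property" of [12].

**Lemma 5.** *Assume $(Q_j)$. Suppose round $a$ has a good level-$j$ draw and is followed by $U_j$ rounds of level less than $j$. Then these $U_j+1$ rounds have drop at least $R_j(z_a)/(20\sigma_j)$.*

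*Proof.* Write $z=z_a$, $z'=z_{a+1}$, $\sigma=\sigma_j$ and $q=\lfloor R_j(z)\rfloor$. If $R_j(z)\le20\sigma$, a single round gives enough drop. Otherwise $q\ge20\sigma$ and $q\ge R_j(z)/2$. Suppose for contradiction that the drop is less than $q/(10\sigma)$.

*Case 1: the menu is empty.* Then $d(z,H_j)>q$, so $h_j(z)\ge q$ and $h_j(z')\ge q-\sigma_0\ge q/2$. By $(Q_j)$, the next $T_j$ rounds have drop at least $q/(2\sigma)$, a contradiction.

*Case 2: (G1) holds.* By (1), $f(z')<g(r)\le f(z)-q/(10\sigma)$, a contradiction.

*Case 3: (G2) holds.* Let $y$ be any of the positions $z_{a+1},\dots,z_{a+U_j+1}$, and put $p=g(r)-f(y)$. Since $f(z')\le g(r)-1$ and $g(r)\le f(z)$, we have $1\le p<q/(10\sigma)$. We claim that
$$h_j(y)\ge p/2. \tag{4}$$

By (1), $z'$ is within $\sigma_0\le\sigma$ of some $v\in M_a\cup\{z\}$. This point satisfies $d(c,v)+h_j(v)/2\le r$. Indeed, if $v\in M_a$ then $h_j(v)=0$, and if $v=z$ then the left side is at most $3q/2$. Therefore
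$$d(c,z')+h_j(z')/2\le r+3\sigma/2.$$
The drop from $z'$ to $y$ is at most $p-1$, so Lemma 3 gives
$$d(c,y)\le r+3\sigma/2+3\sigma(p-1)\le r+3\sigma p .$$

Let $x=\lceil4\sigma p\rceil$, so that $1\le x\le5\sigma p<q$. Suppose some $w\in H_j$ has $d(y,w)\le p/2$. Then $d(c,w)\le r+x$, and
$$g(r+x)\le f(w)\le f(y)+p/2= g(r)-p/2\le g(r)-x/(10\sigma).$$
This contradicts (G2). Hence $d(y,H_j)>p/2$.

Also $d(z,y)\le q+r+3\sigma p\le8q$, so $R_j(y)\ge q-8q/A\ge p/2$. This proves (4).

By (4) and $(Q_j)$, every $T_j$ rounds multiply $p$ by at least $1+1/(2\sigma)$. After $U_j=4\ell\sigma T_j$ rounds we get $p\ge2^{2\ell}>n$. This is impossible, since $f$ takes values in $[0,n]$. ∎

### 2.4 Proof of Theorem 2(b)

After the game stops, keep drawing levels independently, and declare all these extra draws good. The levels then form an infinite i.i.d. sequence.

Fix $j$. Call a block of $2U_j$ consecutive draws *lucky* if one of its first $U_j$ draws is a good level-$j$ draw, and none of the $U_j$ draws following that one has level $j$. By considering the first level-$j$ draw in the block and using Lemma 4, we see that a block is lucky, given the past, with probability at least
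$$\Bigl(1-\bigl(1-\tfrac1{2U_j}\bigr)^{U_j}\Bigr)\cdot\frac14\cdot\bigl(1-\tfrac1{2U_j}\bigr)^{U_j}\ \ge\ \frac13\cdot\frac14\cdot\frac12=\frac1{24}.$$

A window of $T_{j+1}=2mU_j$ consecutive draws consists of $m$ blocks. Its expected number of level-$j$ draws is $m$. Its number of lucky blocks stochastically dominates $\mathrm{Bin}(m,1/24)$. By Chernoff bounds, the following two statements hold except with probability $e^{-m/3}+e^{-m/192}\le2n^{-5}$:

- **(E1)** The window contains at most $2m$ draws of level $j$.
- **(E2)** At least $m/48$ of its blocks are lucky.

By a union bound, with probability at least $3/4$ they hold for all $j<k$ and all windows starting at an index in $\{0,\dots,n\}$. On this event we show that $(Q_j)$ implies $(Q_{j+1})$.

Put $h=h_{j+1}(z_a)$. Suppose that rounds $a,\dots,b-1$ have level at most $j$ and drop $P<h/\sigma_{j+1}$. By truncating, we may assume $b-a\le T_{j+1}$. We must bound the distance moved and exclude the case $b-a=T_{j+1}$.

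*Distance.* We show by induction on $i\in[a,b]$ that $d(z_a,z_i)\le h/2$. By the induction hypothesis, $h_j\le R_j\le3h/(2A)$ at each of $z_a,\dots,z_{i-1}$.

By (E1), rounds $a,\dots,i-1$ consist of at most $2m$ rounds of level $j$ and at most $2m+1$ runs of lower-level rounds. Apply (3) to each level-$j$ round, bounding $\sigma_0$ by $\sigma_j$ times the drop of the round. Apply Lemma 3 to each run. This gives
$$d(z_a,z_i)\le3\sigma_jP+2m\cdot\frac{21h}{2A}+(2m+1)\frac{3h}{4A}\le\frac{3h}{C}+\frac{24mh}{A}\le\frac h2 .$$

*Time.* It follows that $R_j(z_i)\ge h/(2A)$ for all $i\in[a,b]$. If $b-a=T_{j+1}$, then (E2) and Lemma 5 give
$$P\ge\frac m{48}\cdot\frac{h}{40A\sigma_j}=\frac{h}{192000\,\sigma_j}\ge\frac h{\sigma_{j+1}},$$
a contradiction.

So $(Q_k)$ holds with probability at least $3/4$. ∎

## 3. The augmentation scheme

From now on $d$ is the distance in $G$. Set $\sigma_0=200\cdot20^k$, and let $T$ be the resulting number from Section 2. Then define, in this order,
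$$\nu=5K^4,\qquad \gamma=\frac1{16T\nu\sigma_0},\qquad \rho_0=\frac{16TK}{\gamma},\qquad \Delta=16^k\rho_0,$$
$$x_i=50\cdot20^i\Delta\quad(0\le i\le k),\qquad X=x_k=\sigma_0\Delta/4 .$$
Note that $\rho_0$ is an integer and $\rho_0/2>\nu+1$. By (2),
$$XT=2^{O(k)}K^5T^3=n^{5/k}\,2^{O(k^2)}\,\ell^{O(k)}=2^{O((\log n)^{2/3})}. \tag{5}$$

If $G$ has diameter at most $2\Delta$, then Theorem 1 holds with no links at all. So assume the diameter is larger. Then every vertex has a vertex at distance more than $\Delta$ from it.

### 3.1 Stations and exits

Near every vertex there is a place from which a few links suffice to make progress toward every distant target.

**Lemma 6.** *For every vertex $v$ there are a vertex $z\in B(v,2\Delta)$ and a set of at most $K$ vertices, called the exits of $z$, such that:*

- *every exit $e$ satisfies $\rho_0/2\le d(z,e)\le\Delta$;*
- *for every $t$ with $d(z,t)\ge\Delta$, some exit $e$ satisfies $d(e,t)\le d(z,t)-\rho_0/2$.*

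*Proof.* Start with $(z,\rho)=(v,\Delta)$. Let $Y$ be a maximal subset of $B(z,\rho)$ with pairwise distances greater than $\rho/4$. If $|Y|\le n^{1/k}$, stop.

Otherwise, the balls $B(y,\rho/8)$ for $y\in Y$ are disjoint subsets of $B(z,2\rho)$. One of them has fewer than $n^{-1/k}|B(z,2\rho)|$ vertices. Replace $(z,\rho)$ by the corresponding pair $(y,\rho/16)$ and repeat.

Each replacement divides $|B(z,2\rho)|$ by more than $n^{1/k}$, so there are fewer than $k$ replacements. At the end, $\rho$ is an integer in $[\rho_0,\Delta]$, and $d(v,z)\le2\Delta$. Let the exits be the points of $Y$ at distance at least $\rho/2$ from $z$.

Given $t$, take the vertex at distance $\rho$ from $z$ on a shortest path to $t$. Some $e\in Y$ is within $\rho/4$ of it. Then $d(e,t)\le d(z,t)-3\rho/4$. This also gives $d(z,e)\ge3\rho/4$, so $e$ is an exit. ∎

Take a maximal set of vertices with pairwise distances greater than $44\Delta$. Replace each of its members by the vertex given by Lemma 6. Call the resulting vertices *stations*, and let $W$ be the set of stations. Stations are more than $40\Delta$ apart, and every vertex is within $46\Delta\le x_0$ of a station.

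The *zone* of a station $z$ is $B(z,4\Delta)$. Distinct zones are more than $32\Delta$ apart. A vertex that lies in no zone is *free*.

Apply Theorem 2 to the metric space $(W,d/\Delta)$ to obtain a menu rule $(\pi_z)_{z\in W}$.

### 3.2 Pads

For each station $z$, fix a shortest path of length $\nu$ starting at $z$. Number the menus attached to $z$ starting from 0; there are at most $K^3$. If $M$ has number $i$, let $[z,M]$ be the vertex at distance $5Ki$ from $z$ on this path.

The *pad* with center $[z,M]$ is the ball $B([z,M],2K-1)$. Its *shell $i$* is the set of vertices at distance exactly $i$ from the center. Shells $0,\dots,K-1$ form the *core*, and shells $K,\dots,2K-1$ form the *guard*.

Distinct pads are disjoint and nonadjacent. The pads of $z$ lie in $B(z,\nu)$. No exit lies in any pad.

### 3.3 Links

For a station $w$ and $0\le i<k$, put $\beta_i(w)=1/|W\cap B(w,18x_i)|$. If $w\in B(u,9x_i)$, then $B(w,18x_i)\supseteq B(u,9x_i)$. Hence, for every vertex $u$,
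$$\sum_{w\in W\cap B(u,9x_i)}\beta_i(w)\le1. \tag{6}$$

The scheme is as follows.

1. **Cores.** If $M\ne\emptyset$, list its elements as $v_0,\dots,v_{K-1}$, with repetitions if necessary. For $i<K$, every vertex in shell $i$ around $[z,M]$ links to $[v_i,M]$. This center exists because $M$ is attached to $v_i$. If $M=\emptyset$, the core has no links.
2. **Guards.** List the exits of $z$ as $e_0,\dots,e_{K-1}$, with repetitions if necessary. Every vertex in shell $K+i$ of a pad of $z$ links to $e_i$.
3. **Free vertices.** A free vertex $u$ *names* at most one station. It names $w$ with probability
$$\frac\gamma k\sum_{\substack{0\le i<k\\ d(u,w)\le8x_i}}\beta_i(w).$$
By (6), these probabilities sum to at most $\gamma$. If $u$ names $w$, it draws $M$ from $\pi_w$ and links to $[w,M]$. If it names no station, it has no link.
4. All other vertices have no link.

Different vertices choose independently, and nothing depends on the target.

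## 4. Analysis

Fix a target $t$ and let $f=d(\cdot,t)$. A step from $u$ is a *jump* if it goes to $L(u)$, and is *local* otherwise. A jump from a free vertex is a *landing*.

Every step from $u$ ends at a vertex whose $f$-value is at most $\min\{f(u)-1,f(L(u))\}$. A local step decreases $f$ by exactly 1. No vertex is visited twice, so we may reveal each link when its vertex is reached. As before, the *drop* of a part of the route is the decrease of $f$ over it.

Call the route *near* once $f<2\Delta$. It then reaches $t$ within $2\Delta$ steps. **In Lemmas 7–10 the route is stopped as soon as it is near, and each assertion applies only until then.**

### 4.1 Pads execute menus

A guard cannot be crossed by local steps. To see this, let $u$ be a vertex in a pad of $z$ with $f(u)\ge2\Delta$. Then $f(z)\ge\Delta$, so the exit $e$ of $z$ closest to $t$ satisfies
$$f(e)\le f(z)-\rho_0/2<f(u)-1 .$$
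Thus every guard has a *blocking shell*, namely a shell that links to $e$, from which the route must jump.

**Lemma 7.** *If the route is at a vertex outside all pads, then it visits no core before its next landing.*

*Proof.* Suppose otherwise, and consider its first visit to a core. All jumps before this visit start in guards, so they end at exits, which are outside all pads. Hence the route went from outside this pad to its core by local steps only. It then made a local step from every shell of the guard, including the blocking shell. This is impossible. ∎

**Lemma 8.** *Starting at $[z,M]$, the route reaches a free vertex within $10\Delta$ steps. The first free vertex $u$ that it reaches satisfies*
$$f(u)\le\min_{v\in M\cup\{z\}}f(v)-\Delta,\qquad d(u,M\cup\{z\})\le5\Delta .$$
*Starting at an arbitrary vertex, the route reaches a free vertex within $20\Delta$ steps.*

*Proof.* After $i$ consecutive local steps from a center, $f$ has decreased by $i$. The route is therefore at distance exactly $i$ from that center. So it passes through the shells in order until it jumps.

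A jump from the core leads to another center with the same menu $M$. No vertex repeats, so there are at most $K$ such jumps. Let $[z^*,M]$ be the last center in this sequence. Then $z^*\in M\cup\{z\}$.

From $[z^*,M]$ the route makes $K$ local steps, during which it is offered $[v,M]$ for every $v\in M$. It also started at $[z,M]$. Each center is within $\nu$ of its station, so at this point
$$f\le\min_{v\in M\cup\{z\}}f(v)+\nu .$$
Within $K$ more steps, at the blocking shell or earlier, the route jumps to an exit of $z^*$.

By Lemma 7, as long as the route stays in the zone of $z^*$, its only further jumps go to exits of $z^*$. The zone has diameter at most $8\Delta$, so the route leaves it within $8\Delta+1$ steps. The first vertex $u$ outside the zone is free, and $d(u,z^*)=4\Delta+1$.

Exits are within $\Delta$ of $z^*$, so the route has made more than $3\Delta$ local steps since its last exit. This gives the bound on $f(u)$. The total number of steps is at most $(K+2)K+8\Delta+1\le10\Delta$.

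Now consider an arbitrary start. Inside a pad, within $4K$ steps the route either jumps to a center or moves to a vertex outside all pads. From a center, the first part applies. From a zone vertex outside all pads, Lemma 7 shows as above that the route reaches a free vertex within $8\Delta+1$ steps. ∎

### 4.2 Reaching the next station

A *cruise* is the part of the route from a free vertex up to, but not including, the next landing step. By Lemma 7, each step of a cruise is either local or a jump inside $B(z,\Delta)$ for some station $z$. In particular, each step has drop at most $2\Delta$.

**Lemma 9.** *Suppose a segment of a cruise has drop $P$. Then its endpoints are at distance at most $2P+8\Delta$. If $P\ge10\Delta$, the segment contains at least $\Delta$ free vertices.*

*Proof.* List the non-free vertices of the segment in order. Split this list into maximal groups of consecutive entries lying in the same zone. An *episode* is the part of the segment from the first to the last vertex of a group. The endpoints of an episode are within $8\Delta$ of each other, so its drop is also at most $8\Delta$.

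Every step outside the episodes is local and has a free endpoint. Consecutive episodes are separated by more than $32\Delta$ such steps. So there are at most $1+P/(32\Delta)$ episodes. The endpoints of the segment are therefore at distance at most
$$P+8\Delta\bigl(1+P/(32\Delta)\bigr)\le2P+8\Delta.$$

Suppose $P\ge10\Delta$. If there are at least two episodes, more than $32\Delta$ steps lie outside episodes. Otherwise at least $P-8\Delta\ge2\Delta$ steps do. Each such step has a free endpoint, and each vertex is an endpoint of at most two steps. ∎

Suppose a free vertex $u$ names a station $w$. There are three cases.

- If $f(w)<f(u)-\nu-1$, the name is *decisive*. The route takes the link, whichever menu is drawn.
- If $f(w)>f(u)+\nu+1$, the route does not take the link, whichever menu is drawn.
- Otherwise the name is *ambiguous*.

An ambiguous name could bias the distribution of the menu that is executed, so we count it as a failure. Precisely, a cruise starting at $u_0$ *fails* if one of the following happens:

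- **(F1)** It reaches a vertex $y$ with $f(y)\le f(u_0)-X$.
- **(F2)** One of its vertices $u$ with $f(u)>f(u_0)-X$ names a station ambiguously.

**Lemma 10.** *Given the history before the link of $u_0$ is revealed, the cruise fails with probability at most $1/(8T)$.*

*Proof.* **(F2).** Consider any possible cruise. Group its vertices with $f(u)>f(u_0)-X$ by the value of $\lfloor (f(u_0)-f(u))/\Delta\rfloor$. There are at most $X/\Delta=\sigma_0/4$ groups.

By Lemma 9, each group lies within $10\Delta\le x_0$ of its first vertex $u^*$. So every station within $8x_i$ of a vertex of the group lies in $B(u^*,9x_i)$. The vertices have distinct integer $f$-values, so each station is ambiguous for at most $2\nu+3\le3\nu$ of them. By (6), the probabilities of an ambiguous name sum to at most $3\nu\gamma$ over the group.

Thus, along every possible cruise, these conditional probabilities sum to at most $3\nu\gamma\sigma_0/4\le1/(16T)$. This bounds the expected number of ambiguous names, and hence the probability of (F2).

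**(F1).** Let $\alpha(u)$ be the probability that $u$ names a station decisively, with $\alpha(u)=0$ if $u$ is not free. Consider any possible cruise that reaches a vertex $y$ as in (F1). We show that $\alpha$ sums to at least $16T$ over the vertices before $y$.

We have $|W\cap B(y,x_0)|\ge1$ and $|W\cap B(y,x_k)|\le n$. So for some $i<k$, writing $x=x_i$,
$$|W\cap B(y,20x)|\le n^{1/k}\,|W\cap B(y,x)| .$$
Since $3x<X$, the cruise vertices $u$ with $2x\le f(u)-f(y)\le3x$ form a segment with drop at least $x-4\Delta\ge10\Delta$. By Lemma 9, at least $\Delta$ of them are free, and each of them satisfies $d(u,y)\le6x+8\Delta\le7x$.

Let $u$ be such a free vertex, and let $w\in W\cap B(y,x)$. Then
$$d(u,w)\le8x,\qquad f(w)\le f(u)-x,\qquad \beta_i(w)\ge\frac1{|W\cap B(y,20x)|}.$$
Summing over $w$ gives $\alpha(u)\ge\gamma/(kn^{1/k})\ge\gamma/K$. So the sum of $\alpha$ before $y$ is at least $\gamma\Delta/K\ge16T$, as claimed.

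Now let $u_0,u_1,\dots$ be the actual cruise, and define
$$Z_s=\exp\Bigl(\sum_{i<s}\alpha(u_i)\Bigr)\cdot\mathbf 1[\text{none of }u_0,\dots,u_{s-1}\text{ names a station decisively}].$$
Keep $Z_s$ constant after the cruise ends. Since $e^\alpha(1-\alpha)\le1$, this is a nonnegative supermartingale with $Z_0=1$.

A decisive name ends the cruise. So (F1) forces $Z_s\ge e^{16T}$ for some $s$, which has probability at most $e^{-16T}\le1/(16T)$. ∎

### 4.3 Proof of Theorem 1

We show that, from any current vertex and after any history, the route reaches $t$ within $3XT$ further steps with probability at least $1/2$.

By Lemma 8, within $20\Delta$ steps the route is near or at a free vertex. From then on it repeats a *cycle* consisting of a cruise, a landing at some center $[z,M]$, and the walk of Lemma 8 to a free vertex.

We interpret these cycles as a play of the menu game on $(W,d/\Delta)$ with the function $f/\Delta$. The adversary simulates the route, and stops when a cruise fails or the route is near. At each free vertex it first reveals only the named station. If the name is decisive, that station becomes the next position $z_i$. Only then is the menu $M_i$ revealed. Given everything revealed earlier, $M_i$ has distribution exactly $\pi_{z_i}$. As long as no cruise fails, every landing arises in this way.

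We check that the moves satisfy (1). Let $u$ be the first free vertex after the landing at $[z_i,M_i]$. Let $u'$ be the vertex that names $z_{i+1}$. By Lemma 8,
$$f(z_{i+1})<f(u')\le f(u)\le\min_{v\in M_i\cup\{z_i\}}f(v)-\Delta .$$
The cruise from $u$ to $u'$ has drop less than $X$. By Lemmas 8 and 9,
$$d(z_{i+1},M_i\cup\{z_i\})\le5\Delta+(2X+8\Delta)+8x_{k-1}\le4X=\sigma_0\Delta .$$
Dividing both inequalities by $\Delta$ gives (1).

By Theorem 2(b), the game reaches $T$ rounds with probability at most $1/4$. By Lemma 10, one of the first $T+1$ cruises fails with probability at most $(T+1)/(8T)\le1/4$. If neither happens, the route becomes near within $T+1$ cycles.

A cycle whose cruise does not fail has at most $X+10\Delta$ steps. So, with probability at least $1/2$, the route reaches $t$ within
$$20\Delta+(T+1)(X+10\Delta)+2\Delta\le3XT$$
steps.

The links of unvisited vertices are independent of the history, so this argument can be repeated. For every integer $i\ge0$, the route takes more than $3XT\cdot i$ steps with probability at most $2^{-i}$. Its expected length is therefore at most $6XT$.

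Finally, take $i=3\ell$ and a union bound over all source–target pairs. With probability at least $1-1/n$, every route has at most $9\ell XT$ steps. By (5), both bounds are $2^{O((\log n)^{2/3})}$. ∎

## 5. Unit edge lengths are necessary

The model also makes sense for graphs with positive edge lengths. Greedy routing still moves to the neighbor closest to $t$, and we still count steps. In this setting Theorem 1 fails.

**Proposition 11.** *For infinitely many $n$ there is an $n$-vertex graph with positive edge lengths in which, under every augmentation scheme, some pair needs $\Omega(n^{1/3})$ expected steps.*

*Proof.* Let $q$ be a prime and $\varepsilon=1/(10q)$. Take the $q^2$ *points* $P=(x,y)\in\{0,\dots,q-1\}^2$ and the $q^2$ *lines* $\lambda$ of the form $y\equiv ax+b\pmod q$. Build a graph as follows.

- Join two points by an edge of length 1 whenever their $x$-coordinates differ by 1.
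- For each line $\lambda$, add a vertex $t_\lambda$.
- For each point $P=(x,y)\in\lambda$, add a vertex $v_{P,\lambda}$. Join it to $P$ with length $\varepsilon/2$, and to $t_\lambda$ with length $2-\varepsilon x-\varepsilon/2$.

The graph has $n=q^3+2q^2$ vertices.

A point $P=(x,y)\in\lambda$ is at distance $2-\varepsilon x$ from $t_\lambda$. Points not on $\lambda$, and the other targets, are at distance more than $2.9$. So, for $x<q-1$, the neighbor of $P$ closest to $t_\lambda$ is the next point of $\lambda$.

Any vertex closer to $t_\lambda$ than $P$ is $t_\lambda$, or $v_{P,\lambda}$, or of the form $P'$ or $v_{P',\lambda'}$ with $P'\in\lambda\setminus\{P\}$. In every case, this vertex and $P$ together determine $\lambda$. Hence $L(P)$ is closer to $t_\lambda$ than $P$ for at most one of the $q$ lines through $P$.

Choose $\lambda$ uniformly at random, and route from its point with $x=0$ to $t_\lambda$. With probability at least $1/2$, none of the first $\lfloor q/2\rfloor$ points of $\lambda$ has a link closer to $t_\lambda$ than itself. The route then visits all of these points. So for some $\lambda$ the expected number of steps is at least $\lfloor q/2\rfloor/2$. ∎
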